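\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\girth}{\operatorname{girth}}

\begin{document}

\title[Groupoids and covariance algebras beyond amenable groups]{Groupoid algebras and covariance algebras beyond amenable groups}
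\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c$ be a continuous cocycle from an \'etale groupoid $\cG$ to a discrete group $G$, and let $P\subseteq G$ be a unital subsemigroup. For amenable $G$, Clark and Fletcher determined when $C_r^*(\cG)$ is the covariance algebra of the associated product system over $P$. We simplify their criterion and show that, for every $G$, it determines when $C_r^*(\cG)$ is the reduced covariance algebra. For countable $G$, we prove that their theorem holds for all groupoids if and only if the reduced $C^*$-algebra of the left inverse hull of $P$ is nuclear. This is also equivalent to the equality of the full and reduced covariance algebras of all product systems over $P$. For a single groupoid, amenability of $c$ can replace amenability of $G$. We show that it is not necessary, by constructing a non-amenable action of a finitely generated group on a locally compact space whose full and reduced crossed products coincide.
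\end{abstract}

\maketitle

\section{Introduction}

A continuous cocycle $c$ from an \'etale groupoid $\cG$ to a discrete group $G$ gives a grading of $C_r^*(\cG)$. We study when the whole algebra can be recovered from the part of the grading that lies over a unital subsemigroup $P\subseteq G$.

For $P=\mathbb N$ in $G=\ZZ$, Rennie, Robertson, and Sims recovered $C_r^*(\cG)$ as a Cuntz--Pimsner algebra \cite{RRS1}. Clark and Fletcher \cite{CF} treated general $P$ using Sehnem's covariance algebras \cite{Se1}. When $c$ has a factorisation property that they call being unperforated, the homogeneous subspaces over $P$ form a product system $\bX(\cG)$. Their main theorem \cite[Theorem~4.6]{CF} assumes that $G$ is amenable. It says that the covariance algebra of $\bX(\cG)$ is canonically isomorphic to $C_r^*(\cG)$ if and only if $c^{-1}(P)$ generates $\cG$ and a family of range conditions holds, with one condition for each alternating word in $P$.

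A reduced covariance algebra has since been introduced by Dor-On, Kakariadis, Katsoulis, Laca, and Li \cite{DKKLL}, and Sehnem has identified it with the $C^*$-envelope of the tensor algebra \cite{Se2}. For compactly aligned product systems there are known substitutes for amenability of $G$: amenability of a groupoid attached to a quasi-lattice order \cite{RRS2}, or a controlled map from a right LCM semigroup into an amenable group \cite{KKLL}. The recent nuclearity results of Kakariadis and Paraskevas for general product systems again assume that $G$ is amenable \cite{KP}. Some hypothesis is needed in the theorem of Clark and Fletcher, since for $\cG=G=P$ its conclusion is that $C^*(G)=C_r^*(G)$.

In this paper we find the optimal hypothesis. We first show that only the range conditions involving two elements of $P$ need to be checked, and that for every group $G$ the resulting criterion decides whether $C_r^*(\cG)$ is the reduced covariance algebra (Theorem~\ref{thm:reduced}). Our main result is Theorem~\ref{thm:main}. For countable $G$, it says that the conclusion of Clark and Fletcher holds for all groupoids if and only if the reduced $C^*$-algebra of the left inverse hull of $P$ is nuclear. The same condition is necessary and sufficient for the full and reduced covariance algebras of every product system over $P$ to agree. No alignment or exactness assumption is involved. In Section~\ref{sec:special} we deduce the corresponding result for Cuntz--Nica--Pimsner algebras.

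For a single groupoid there is a natural notion of amenability of the cocycle (Definition~\ref{def:amenable}), and this too can replace amenability of $G$. One would like it to be necessary. It is necessary when $G$ is exact and $c^{-1}(e)$ is amenable (Proposition~\ref{prop:exact}), but in Section~\ref{sec:examples} we show that it is not necessary in general. The counterexample is a non-amenable action of a finitely generated group on a locally compact Hausdorff space whose full and reduced crossed products coincide (Theorem~\ref{thm:counter}). Non-amenable groupoids whose full and reduced algebras coincide were found by Willett \cite{Wi} and by Alekseev and Finn-Sell \cite{AFS}. Anantharaman-Delaroche asked whether the transformation groupoid of a discrete group can have this behaviour \cite{AD}, and Theorem~\ref{thm:counter} answers her question. For exact groups there is no such action, by results of Matsumura \cite{Mat} and of Buss, Echterhoff, and Willett \cite{BEW}. We do not know whether amenability of $c$ is necessary when $G$ is exact and $c^{-1}(e)$ is not amenable.

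\section{Background and preliminaries}

Throughout, $G$ is a discrete group with identity $e$ and left regular representation $\lambda$, and $P\subseteq G$ is a unital subsemigroup. Tensor products of $C^*$-algebras are minimal.

\subsection{Fell bundles}

Our reference is \cite{Ex}. A Fell bundle $\cC=(C_g)_{g\in G}$ has \emph{weak containment} if the canonical map $C^*(\cC)\to C_r^*(\cC)$ is injective. A $G$-graded $C^*$-algebra is the reduced algebra of its Fell bundle whenever it has a faithful conditional expectation onto the unit fibre that kills the other fibres \cite[Chapter~19]{Ex}. In particular, $C_r^*(\cC\otimes D)=C_r^*(\cC)\otimes D$ for every $C^*$-algebra $D$. The next lemma is the standard argument behind Exel's approximation property.

\begin{lem}\label{lem:absorb}
Let $\pi$ be a representation of $\cC$ on $H$. Suppose that there are isometries $V_n:H\to H\otimes\ell^2(G)$ such that $V_n^*(\pi(b)\otimes\lambda_g)V_n\to\pi(b)$ weakly, for each $g\in G$ and all $b$ in a subset of $C_g$ with dense span. Then $\pi$ extends to $C_r^*(\cC)$.
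\end{lem}
\begin{proof}
By Fell's absorption principle \cite[Chapter~18]{Ex}, the representation $b\mapsto\pi(b)\otimes\lambda_g$ is contractive for the reduced norm. So are its compressions and their weak limit.
\end{proof}

\subsection{Product systems and covariance algebras}\label{sub:cov}

A product system $\bX$ over $P$ with coefficient algebra $A$ consists of $C^*$-correspondences $\bX_p$ over $A$, with $\bX_e=A$, and associative multiplication isomorphisms $\bX_p\otimes_A\bX_q\to\bX_{pq}$ extending the module actions. As in \cite{Se1}, left actions are nondegenerate. The Toeplitz algebra $\cT_\bX$ is generated by a universal representation $t$ of $\bX$ and is graded by $G$. The subspace $\cT_\bX^g$ is densely spanned by the monomials
\[
t(x_1)t(x_2)^*\cdots t(x_{n-1})t(x_n)^*,\qquad x_i\in\bX_{p_i},\quad p_1p_2^{-1}\cdots p_{n-1}p_n^{-1}=g.
\]
On the Fock module $\bigoplus_{p\in P}\bX_p$, an element of $\cT_\bX^g$ maps $\bX_p$ into $\bX_{gp}$ if $gp\in P$, and kills $\bX_p$ otherwise.

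The covariance algebra $A\times_\bX P$ is the quotient of $\cT_\bX$ by the ideal generated by a certain ideal $J_e$ of $\cT_\bX^e$ \cite[Definition~3.2]{Se1}. The ideal $J_e$ is defined by the vanishing of a limit of norms on submodules of the Fock module, so it contains every element of $\cT_\bX^e$ that acts as zero on the Fock module. The grading descends to $A\times_\bX P$ and gives a Fell bundle $\cC=(C_g)_{g\in G}$. A homomorphism of $A\times_\bX P$ that is faithful on $A$ is faithful on $C_e$ \cite[Theorem~3.10]{Se1}. Since the relations imposed on $\cT_\bX$ lie in degree $e$, we have $A\times_\bX P=C^*(\cC)$. The \emph{reduced covariance algebra} is $A\times_{\bX,r}P:=C_r^*(\cC)$.

\subsection{Groupoids and cocycles}

All groupoids are second-countable, locally compact, Hausdorff, and \'etale, and all cocycles are continuous. Such a groupoid is amenable if and only if its reduced $C^*$-algebra is nuclear, if and only if it has an invariant mean for every quasi-invariant measure \cite[Corollaries~3.3.8 and~6.2.14]{ADR}. Amenability passes to closed subgroupoids, and implies that the full and reduced $C^*$-algebras agree.

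Given a cocycle $c:\cG\to G$, an element $g\in G$, and a unit $u$, we put
\[
\cG_g:=c^{-1}(g),\qquad U_g:=r(\cG_g),\qquad \omega(u):=c(r^{-1}(u))=\{g:u\in U_g\}.
\]
Each $U_g$ is open, and $\omega(r(\gamma))=c(\gamma)\omega(s(\gamma))$ for $\gamma\in\cG$. The transformation groupoid of a partial action of $G$ with domains $U_g$ is $\{(u,g):u\in U_g\}$, where $(u,g)$ has range $u$ and source $g^{-1}u$. Its canonical cocycle $(u,g)\mapsto g$ satisfies $\cG_e=\cG^{(0)}$.

Let $B_g$ be the closure of $C_c(\cG_g)$ in $C_r^*(\cG)$. Then $\cB:=(B_g)_{g\in G}$ is a Fell bundle with $B_e=C_r^*(\cG_e)$. Restriction of functions gives a faithful conditional expectation onto $B_e$, and so $C_r^*(\cB)=C_r^*(\cG)$. If $\cG_e$ is amenable, then the $C^*$-identity shows that the full and reduced norms agree on each $C_c(\cG_g)$. Hence
\begin{equation}\label{eq:full}
C^*(\cB)=C^*(\cG)\quad\text{whenever $\cG_e$ is amenable.}
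\end{equation}

The cocycle is \emph{unperforated} if $\cG_{pq}=\cG_p\cG_q$ for all $p,q\in P$. This is equivalent to asking that $U_{pq}\subseteq U_p$ for all $p,q\in P$. We use the following results of Clark and Fletcher, which do not require amenability.

\begin{thm}[{\cite[Propositions~3.5, 4.4, and~4.5]{CF}}]\label{thm:CF}
If $c$ is unperforated, then $\bX(\cG):=\bigsqcup_{p\in P}B_p$ is a product system with coefficient algebra $B_e$. Its inclusion in $C_r^*(\cG)$ induces a surjective homomorphism $\widehat I:B_e\times_{\bX(\cG)}P\to C_r^*(\cG)$ if and only if $c^{-1}(P)$ generates $\cG$ and
\begin{equation}\label{eq:CF}
U_p\cap r(\cG_{p_1}\cG_{p_2}^{-1}\cdots\cG_{p_{n-1}}^{-1}\cG_{p_n})\subseteq
\overline{\bigcup_{m\in pP\cap p_1p_2^{-1}\cdots p_{n-1}^{-1}p_nP}U_m}
\end{equation}
for all odd $n$ and all $p,p_1,\ldots,p_n\in P$.
\end{thm}

\subsection{The groupoid of the left inverse hull}\label{sub:hull}

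Write $g\le h$ if $g^{-1}h\in P$. This is a left-invariant preorder on $G$, and $K_F:=\bigcap_{g\in F}gP$ is the set of upper bounds of $F\subseteq G$. We call $S\subseteq G$ \emph{connected} if any two of its elements are joined by a finite sequence in $S$ whose consecutive terms are comparable. Let $\cF$ be the set of finite connected subsets of $G$ containing $e$, and let
\[
\Sigma:=\{S\subseteq G: e\in S,\ S\text{ is connected, and }K_F\ne\emptyset\text{ for all finite }F\subseteq S\}.
\]
If $g\in S\in\Sigma$, then $g^{-1}S\in\Sigma$.

Now suppose that $G$ is countable. The set $\cJ:=\{K_F:F\in\cF\}\setminus\{\emptyset\}$ consists of the nonempty constructible right ideals of $P$. A \emph{filter} is a nonempty subset of $\cJ$ that is closed under finite intersections and under passing to larger members of $\cJ$. The filters form a compact metrisable space $\Omega\subseteq\{0,1\}^{\cJ}$. For $S\in\Sigma$, let $[S]$ be the filter generated by $\{K_F:F\in\cF,\ F\subseteq S\}$. The set $\Sigma$ is Borel in $\{0,1\}^G$, and the map $S\mapsto[S]$ is Borel.

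The group $G$ acts partially on $\Omega$ by translating ideals, with
\[
\omega(\chi)=\bigcup\{F\in\cF:K_F\in\chi\}\quad\text{and}\quad g^{-1}[S]=[g^{-1}S]\quad\text{for }g\in S\in\Sigma.
\]
We have $\omega(\chi)\in\Sigma$ and $[\omega(\chi)]=\chi$. Let $\cU_P$ be the transformation groupoid. Its cocycle is unperforated, because $pq\in F$ implies that $K_F\subseteq pP=K_{\{e,p\}}$.

The groupoid $\cU_P$ is the universal groupoid of the left inverse hull $I_l(P)$, which is the inverse semigroup generated by the left translations of $P$. Thus $C_r^*(\cU_P)\cong C_r^*(I_l(P))$, where the zero of $I_l(P)$, if there is one, is identified with $0$; see \cite{Li}. In particular, $\cU_P$ is amenable if and only if $C_r^*(I_l(P))$ is nuclear. If $P$ satisfies Li's independence condition, as every quasi-lattice order does, then this algebra is the reduced semigroup $C^*$-algebra $C_\lambda^*(P)$ \cite{Li,No}.

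\section{Groupoid $C^*$-algebras as reduced covariance algebras}

We begin by replacing \eqref{eq:CF} with its case $n=1$. Clark and Fletcher make this reduction when the inclusions hold without taking closures \cite[Lemma~4.1]{CF}. A Baire category argument removes that restriction.

\begin{defn}
A cocycle $c:\cG\to G$ is \emph{admissible} if it is unperforated, $c^{-1}(P)$ generates $\cG$, and
\begin{equation}\label{eq:R}
U_p\cap U_q\subseteq\overline{\bigcup_{m\in pP\cap qP}U_m}\qquad\text{for all }p,q\in P.
\end{equation}
\end{defn}

\begin{lem}\label{lem:baire}
If $c$ is admissible, then \eqref{eq:CF} holds for all odd $n$, and $\omega(u)\in\Sigma$ for every unit $u$.
\end{lem}
\begin{proof}
By \eqref{eq:R}, each of the sets $(U_p\cap U_q)\setminus\bigcup_{m\in pP\cap qP}U_m$ lies in the boundary of an open set, and so is nowhere dense. Only countably many of them are nonempty, because $c(\cG)$ is countable. Since $\cG$ is a countable union of open bisections, the saturation of their union is meagre. Its complement $Y$ is a dense invariant set of units.

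We claim that $\omega(u)$ is directed for $u\in Y$. Preorder $r^{-1}(u)$ by declaring that $\alpha\le\beta$ if $c(\alpha)\le c(\beta)$. Suppose that $\alpha\le\beta$ and $\alpha\le\beta'$, and put $p:=c(\alpha^{-1}\beta)$ and $q:=c(\alpha^{-1}\beta')$. Since $s(\alpha)\in Y\cap U_p\cap U_q$, there exists $\delta$ with $r(\delta)=s(\alpha)$ and $c(\delta)\in pP\cap qP$. Then $\alpha\delta$ is an upper bound for $\beta$ and $\beta'$. It follows that having a common upper bound is an equivalence relation on $r^{-1}(u)$. Every $\gamma\in r^{-1}(u)$ is a product of elements of $c^{-1}(P)$ and their inverses, and the partial products form a sequence from $u$ to $\gamma$ whose consecutive terms are comparable. Hence there is only one equivalence class, which proves the claim.

The left-hand side of \eqref{eq:CF} is open, and by the claim its intersection with $Y$ lies in the union on the right-hand side. This gives \eqref{eq:CF}. For an arbitrary unit $u$, the partial products above show that $\omega(u)$ is connected. If $F\subseteq\omega(u)$ is finite, then the nonempty open set $\bigcap_{g\in F}U_g$ meets $Y$, and so $F$ has an upper bound.
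\end{proof}

\begin{thm}\label{thm:reduced}
Let $G$ be any discrete group and let $c:\cG\to G$ be unperforated. The inclusion of $\bX(\cG)$ in $C_r^*(\cG)$ induces an isomorphism
\[
C_r^*(\cG_e)\times_{\bX(\cG),r}P\cong C_r^*(\cG)
\]
if and only if $c$ is admissible. It induces an isomorphism
\begin{equation}\label{eq:iso}
C_r^*(\cG_e)\times_{\bX(\cG)}P\cong C_r^*(\cG)
\end{equation}
if and only if $c$ is admissible and $\cB$ has weak containment.
\end{thm}
\begin{proof}
Either isomorphism gives a surjection $\widehat I$ as in Theorem~\ref{thm:CF}, and so forces $c$ to be admissible.

Suppose that $c$ is admissible. By Lemma~\ref{lem:baire} and Theorem~\ref{thm:CF}, the surjection $\widehat I$ exists. Let $\cC$ be the Fell bundle of the covariance algebra. Then $\widehat I(C_g)\subseteq B_g$ for each $g$. As $\widehat I$ is faithful on the coefficient algebra, it is faithful on $C_e$, and hence isometric on each $C_g$. Applying the contractive projection of $C_r^*(\cB)$ onto $B_g$ to the dense subspace $\sum_h\widehat I(C_h)$ shows that $\widehat I(C_g)=B_g$. Thus $\widehat I$ restricts to an isomorphism of Fell bundles $\cC\cong\cB$. This identifies $C_r^*(\cC)$ with $C_r^*(\cG)$, and identifies $\widehat I$ with the canonical map $C^*(\cB)\to C_r^*(\cB)$.
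\end{proof}

Fell bundles over amenable groups have weak containment, so Theorem~\ref{thm:reduced} contains \cite[Theorem~4.6]{CF}. Together with the main theorem of \cite{Se2}, it also shows that $C_r^*(\cG)$ is the $C^*$-envelope of the tensor algebra of $\bX(\cG)$ for every admissible cocycle.

\section{Groupoid $C^*$-algebras as full covariance algebras}

From now on $G$ is countable. Our goal is to determine the pairs $(G,P)$ for which admissibility alone implies \eqref{eq:iso}. We start with a condition on a single cocycle.

\begin{defn}\label{def:amenable}
A cocycle $c:\cG\to G$ is \emph{amenable} if there are Borel maps $\xi_n$ from $\cG^{(0)}$ to the nonnegative unit vectors of $\ell^2(G)$ such that
\[
\|\xi_n(r(\gamma))-\lambda_{c(\gamma)}\xi_n(s(\gamma))\|\to0\qquad\text{for every }\gamma\in\cG.
\]
\end{defn}

If $G$ is amenable, then so is $c$, with each $\xi_n$ constant. If $\cG$ is amenable, then again so is $c$: push approximately invariant probability measures on the fibres $r^{-1}(u)$ forward along $c$, and take square roots. For amenable $G$, the second assertion below is in \cite{RW}.

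\begin{prop}\label{prop:cocycle}
If $c$ is amenable, then $\cB$ has weak containment. If $\cG_e$ is also amenable, then $\cG$ is amenable.
\end{prop}
\begin{proof}
Let $\pi$ be a nondegenerate representation of $C^*(\cB)$ on $H$, and extend its restriction to $C_0(\cG^{(0)})$ to the bounded Borel functions. Put $\xi_{n,h}(u):=\xi_n(u)(h)$ and define isometries by $V_n\eta:=\sum_{h\in G}\pi(\xi_{n,h})\eta\otimes\delta_h$.

Let $O\subseteq\cG_g$ be an open bisection, let $\theta:r(O)\to s(O)$ be the associated homeomorphism, and let $f\in C_c(O)$. Then $\pi(f)\pi(\varphi)=\pi(\varphi\circ\theta)\pi(f)$, where $\varphi\circ\theta$ is extended by zero. This holds for $\varphi\in C_0(\cG^{(0)})$, and so for all bounded Borel $\varphi$ by taking bounded pointwise limits. Therefore
\[
V_n^*(\pi(f)\otimes\lambda_g)V_n=\sum_{h\in G}\pi(\xi_{n,gh})\pi(f)\pi(\xi_{n,h})=\pi(k_n)\pi(f),
\]
where $k_n(u)=\langle\xi_n(u),\lambda_g\xi_n(\theta(u))\rangle$ on $r(O)$ and $k_n=0$ elsewhere. As $k_n\to1_{r(O)}$ boundedly and pointwise, Lemma~\ref{lem:absorb} gives the first assertion.

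Suppose that $\cG_e$ is amenable, so that $B_e$ is nuclear. Let $\pi$ and $\rho$ be commuting nondegenerate representations of $C_r^*(\cG)$ and of a $C^*$-algebra $D$. By nuclearity and the $C^*$-identity, $\pi\times\rho$ is contractive for the minimal norm on each $B_g\odot D$. It therefore gives a representation of $\cB\otimes D$. The isometries $V_n$ intertwine $\rho$ and $\rho\otimes1$, so by Lemma~\ref{lem:absorb} this representation extends to $C_r^*(\cG)\otimes D$. Hence $C_r^*(\cG)$ is nuclear.
\end{proof}

A general product system has no unit space on which to define the functions $\xi_n$. As in \cite{ABF}, we work instead in the centre of the von Neumann algebra generated by the unit fibre.

\begin{prop}\label{prop:all}
If $\cU_P$ is amenable, then $A\times_\bX P=A\times_{\bX,r}P$ for every product system $\bX$ over $P$.
\end{prop}
\begin{proof}
Let $\cC$ be as in Section~\ref{sub:cov}, and let $\pi$ be a nondegenerate representation of $C^*(\cC)$ on $H$. Let $Q_g$ be the projection onto the closed span of $\pi(C_g)H$. This is the support projection of the ideal of $C_e$ spanned by $C_gC_g^*$, so it is central in $\pi(C_e)''$. Also, $Q_e=1$. The joint spectral measure of the $Q_g$ gives a representation $Q$ of the bounded Borel functions on $\{0,1\}^G$ with $Q(1_{\{S:g\in S\}})=Q_g$.

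If $b\in C_g$, then $\pi(b)$ maps $Q_hH$ into $Q_{gh}H$ and $\pi(b)^*$ maps $Q_{gh}H$ into $Q_hH$. Hence $\pi(b)Q_h=Q_{gh}\pi(b)$, and so for every bounded Borel function $\varphi$ we have
\begin{equation}\label{eq:Q}
\pi(b)Q(\varphi)=Q(\varphi^g)\pi(b),\qquad\text{where }\varphi^g(S):=\varphi(g^{-1}S).
\end{equation}

We claim that the spectral measure is concentrated on $\Sigma$. If $b$ is a monomial of degree $g$, then the degrees of its initial subwords, together with $e$, form a set $F\in\cF$ containing $g$. The range of $\pi(b)$ lies in $Q_hH$ for every $h\in F$. Thus
\[
Q_g\le\bigvee_{F\in\cF,\ g\in F}\ \prod_{h\in F}Q_h,
\]
and so almost every $S$ contains $e$ and is connected. Next let $F\subseteq G$ be finite with $K_F=\emptyset$, and take $b_g,d_g\in\cT_\bX^g$ for each $g\in F$. On the Fock module, $b_gd_g^*$ preserves every $\bX_p$, and kills it unless $p\in gP$. Hence $\prod_{g\in F}b_gd_g^*$ acts as zero, and so lies in $J_e$. The ideals spanned by the sets $C_gC_g^*$ for $g\in F$ therefore have zero product, which gives $\prod_{g\in F}Q_g=0$. There are only countably many such $F$, so the claim follows.

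Let $\xi_n$ witness the amenability of the cocycle on $\cU_P$. Put $\zeta_n(S):=\xi_n([S])$ for $S\in\Sigma$ and $\zeta_n(S):=0$ otherwise, and write $\zeta_{n,h}(S):=\zeta_n(S)(h)$. By the claim, $V_n\eta:=\sum_hQ(\zeta_{n,h})\eta\otimes\delta_h$ defines an isometry. For $b\in C_g$, equation \eqref{eq:Q} gives
\[
V_n^*(\pi(b)\otimes\lambda_g)V_n=Q(k_n)Q_g\pi(b),\qquad k_n(S):=\langle\zeta_n(S),\lambda_g\zeta_n(g^{-1}S)\rangle.
\]
If $g\in S\in\Sigma$, then $([S],g)\in\cU_P$ has source $[g^{-1}S]$, and so $k_n(S)\to1$. Thus $Q(k_n)Q_g\to Q_g$ strongly, and Lemma~\ref{lem:absorb} applies.
\end{proof}

For the converse we cannot simply test \eqref{eq:iso} on $\cU_P$. Non-amenability of a partial action need not separate the full and reduced norms, as we shall see in Section~\ref{sec:examples}, and $\cU_P$ need not satisfy \eqref{eq:R}. The next two lemmas deal with these problems in turn. The first adapts a multiplicative domain argument of Matsumura \cite{Mat}.

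\begin{lem}\label{lem:extension}
Suppose that $\cU_P$ is not amenable. Then there is a partial action of $G$ on a compact metrisable space $Z$, with transformation groupoid $\cH$, such that the cocycle on $\cH$ is unperforated, $\omega(z)\in\Sigma$ for all $z\in Z$, and $C^*(\cH)\ne C_r^*(\cH)$.
\end{lem}
\begin{proof}
Choose a quasi-invariant probability measure $\mu$ on $\Omega$ for which there is no invariant mean. Let $\nu$ be the measure on $\cU_P$ obtained by integrating the counting measures on the range fibres against $\mu$. Using $r$, regard $M:=L^\infty(\Omega,\mu)$ as a subalgebra of $N:=L^\infty(\cU_P,\nu)$. Left translation gives isomorphisms $\alpha_g:1_{U_{g^{-1}}}N\to1_{U_g}N$ that carry $1_{U_{g^{-1}}}M$ onto $1_{U_g}M$. An invariant mean is the same thing as a conditional expectation $N\to M$ that commutes with every $\alpha_g$.

Restricting to the ideals $C_0(U_g)M$ and $C_0(U_g)N$ gives partial actions on the $C^*$-algebras $M$ and $N$, and $M\rtimes_rG\subseteq N\rtimes_rG$. Let $\kappa$ be the Koopman representation of the algebraic partial crossed product of $M$ on $L^2(\Omega,\mu)$. Thus $\kappa(a\delta_g)=av_g$, where $v_g$ is the weighted composition operator implementing $\alpha_g$.

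Suppose that $\kappa$ is contractive for the reduced norm. By Arveson's theorem it extends to a unital completely positive map $\Phi$ on $N\rtimes_rG$, whose multiplicative domain contains $M\rtimes_rG$. Since $N$ commutes with $M$, we have $\Phi(N)\subseteq M'=M$. For $a\in C_0(U_g)$ and $x\in1_{U_{g^{-1}}}N$, applying $\Phi$ to the identity $(a\delta_g)x(a\delta_g)^*=|a|^2\alpha_g(x)$ gives
\[
|a|^2\alpha_g(\Phi(x))=|a|^2\Phi(\alpha_g(x)).
\]
Hence $\Phi|_N$ is an invariant mean, which is a contradiction.

So there is a finite sum $f=\sum_gf_g\delta_g$, with $f_g\in C_0(U_g)M$, such that $\|\kappa(f)\|>\|f\|_r$. Since $G$ is countable, there is a separable unital $C^*$-subalgebra $D\subseteq M$ that contains the $f_g$ and the image of $C(\Omega)$, and satisfies $\alpha_g(C_0(U_{g^{-1}})D)\subseteq D$ for all $g$. An approximate identity for $C_0(U_g)$ shows that $D\cap C_0(U_g)M=C_0(U_g)D$. Thus the partial action restricts to $D$, and the norm of $f$ in $D\rtimes G$ exceeds its norm in $D\rtimes_rG$.

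Let $Z$ be the spectrum of $D$, and let $\tau:Z\to\Omega$ be dual to the map $C(\Omega)\to D$. The domains of the partial action on $Z$ are the sets $\tau^{-1}(U_g)$, so $\omega(z)=\omega(\tau(z))$. The remaining assertions now follow from Section~\ref{sub:hull}.
\end{proof}

To obtain \eqref{eq:R} we add a dense set of isolated units. The new orbits copy finite pieces of the old ones, and an extra coordinate lets them leave every compact set before the copied piece ends.

\begin{lem}\label{lem:cone}
Suppose that $\cU_P$ is not amenable. Then there is a groupoid $\cG$ with an admissible cocycle $c:\cG\to G$ such that $\cG_e=\cG^{(0)}$ and $C^*(\cG)\ne C_r^*(\cG)$.
\end{lem}
\begin{proof}
Take $Z$ and $\cH$ from Lemma~\ref{lem:extension}. Fix a length function $|\cdot|$ on $G$ with finite balls, and a sequence $(z_n,t_n)_{n\ge1}$ in $Z\times(0,1]$ all of whose tails are dense. Put
\[
F_n:=\{h\in\omega(z_n):|h|<n\},\qquad \phi_n(h):=t_n\max\{0,1-|h|/n\}.
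\]
Then $|\phi_n(hg)-\phi_n(h)|\le|g|/n$. Since $\omega(z_n)\in\Sigma$, the finite set $F_n$ has an upper bound $m_n$. Let $L_n:=\{h\in G:h\le m_n\}$, which contains $F_n$, and define
\begin{align*}
W&:=(Z\times(0,1])\sqcup\{(n,h):n\ge1,\ h\in L_n\},\\
W_0&:=(Z\times(0,1])\sqcup\{(n,h):n\ge1,\ h\in F_n\}.
\end{align*}
Let $\sigma=(\sigma_1,\sigma_2):W_0\to Z\times(0,1]$ be the identity on $Z\times(0,1]$ and send $(n,h)$ to $(h^{-1}z_n,\phi_n(h))$. We declare each $(n,h)$ to be isolated in $W$. A basic neighbourhood of $(z,t)$ is obtained from $\sigma^{-1}(O)$, where $O$ is an open neighbourhood of $(z,t)$ in $Z\times(0,1]$, by deleting finitely many points $(n,h)$. The map $\sigma$ is then continuous and proper, $W_0$ is clopen, and $W$ is second-countable, locally compact, and Hausdorff.

Define a partial action of $G$ on $W$ by
\[
g^{-1}(z,t):=(g^{-1}z,t)\ \text{ if }g\in\omega(z),\qquad g^{-1}(n,h):=(n,hg)\ \text{ if }hg\in L_n.
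\]
To see that it is continuous with open domains, suppose that $(n_k,h_k)\to(z,t)$ and $g\in\omega(z)$. Eventually $h_k\in F_{n_k}$, and $n_k\to\infty$ because each $F_n$ is finite. Since $h_k^{-1}z_{n_k}\to z$, we eventually have $h_kg\in\omega(z_{n_k})$. Moreover, $\phi_{n_k}(h_kg)\to t>0$. So eventually $h_kg\in F_{n_k}$, and $(n_k,h_kg)\to(g^{-1}z,t)$, as required. Let $\cG$ be the transformation groupoid.

We have $\omega(z,t)=\omega(z)$ and $\omega(n,h)=\{g:g\le h^{-1}m_n\}$. Each of these sets contains $p$ whenever it contains $pq$, for $p,q\in P$, so $c$ is unperforated. Each is connected, so $c^{-1}(P)$ generates $\cG$. If $(n,h)\in U_p\cap U_q$, then $m:=h^{-1}m_n$ lies in $pP\cap qP$ and $(n,h)\in U_m$. The points $(n,h)$ are dense because $\sigma(n,e)=(z_n,t_n)$, and so \eqref{eq:R} holds. Thus $c$ is admissible.

Choose $f\in C_c(\cH)$ with $\|f\|_{C^*(\cH)}>\|f\|_r$, and extend it by zero to $Z\times G$. Choose $\psi\in C_c((0,1])$ with $0\le\psi\le1=\psi(1)$. Let $\Psi\in C_c(W)$ equal $\psi\circ\sigma_2$ on $W_0$ and zero elsewhere. For $(w,g)\in\cG$, put
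\[
\tilde f(w,g):=\Psi(w)\,f(\sigma_1(w),g)\,\Psi(g^{-1}w),
\]
interpreted as zero if $w\notin W_0$. This function is continuous. The compact set $\sigma^{-1}(\supp f(\cdot,g)\times\supp\psi)$ has only isolated points outside $U_g$, so its intersection with $U_g$ is compact. Hence $\tilde f\in C_c(\cG)$.

The regular representation of $\cH$ at $z$ sends $f$ to the matrix
\[
\pi_z(f)=\big(f(h^{-1}z,h^{-1}k)\big)_{h,k\in\omega(z)}.
\]
The regular representation of $\cG$ at $(z,t)$ sends $\tilde f$ to $\psi(t)^2\pi_z(f)$. On the orbit $\{n\}\times L_n$, the matrix of $\tilde f$ is the compression of $\pi_{z_n}(f)$ to $\ell^2(F_n)$, multiplied on both sides by a diagonal contraction and extended by zero. Therefore $\|\tilde f\|_r\le\|f\|_r$. On the other hand, restriction to the closed invariant set $Z\times\{1\}$ takes $\tilde f$ to $f$. So $\|\tilde f\|_{C^*(\cG)}\ge\|f\|_{C^*(\cH)}>\|\tilde f\|_r$.
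\end{proof}

We can now prove our main theorem.

\begin{thm}\label{thm:main}
Let $P$ be a unital subsemigroup of a countable group $G$. The following are equivalent:
\begin{enumerate}[label=\upshape(\roman*)]
\item $C_r^*(I_l(P))$ is nuclear, that is, $\cU_P$ is amenable;
\item $A\times_\bX P=A\times_{\bX,r}P$ for every product system $\bX$ over $P$;
\item every admissible cocycle with values in $G$ is amenable;
\item for every groupoid $\cG$ with an unperforated cocycle $c:\cG\to G$, the inclusion of $\bX(\cG)$ induces an isomorphism $C_r^*(\cG_e)\times_{\bX(\cG)}P\cong C_r^*(\cG)$ if and only if $c^{-1}(P)$ generates $\cG$ and \eqref{eq:R} holds.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition~\ref{prop:all} shows that (i) implies (ii), and Theorem~\ref{thm:reduced} shows that (ii) implies (iv).

Assume (i), and let $\xi_n$ witness the amenability of the cocycle on $\cU_P$. If $c:\cG\to G$ is admissible, then by Lemma~\ref{lem:baire} we have a Borel map $u\mapsto[\omega(u)]$ from $\cG^{(0)}$ to $\Omega$. For $\gamma\in\cG$, the pair $([\omega(r(\gamma))],c(\gamma))$ belongs to $\cU_P$ and has source $[\omega(s(\gamma))]$. Hence the maps $u\mapsto\xi_n([\omega(u)])$ show that $c$ is amenable. So (i) implies (iii). By Proposition~\ref{prop:cocycle} and Theorem~\ref{thm:reduced}, (iii) implies (iv).

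Finally, suppose that (i) fails, and take $\cG$ and $c$ from Lemma~\ref{lem:cone}. Then $c$ is admissible, but by \eqref{eq:full} the bundle $\cB$ does not have weak containment. By Theorem~\ref{thm:reduced}, (iv) fails.
\end{proof}

\section{Specialising to quasi-lattice orders and to exact groups}\label{sec:special}

For a quasi-lattice ordered group, condition (i) of Theorem~\ref{thm:main} says that $C_\lambda^*(P)$ is nuclear. This gives the following extension of \cite[Theorem~5.3]{CF}. We refer to \cite[Section~2.4]{CF} for compact alignment, $\tilde\phi$-injectivity, and the Cuntz--Nica--Pimsner algebra $\mathcal{NO}_\bX$. We put $U_{p\vee q}:=\emptyset$ when $p$ and $q$ have no common upper bound.

\begin{thm}
Let $(G,P)$ be a countable quasi-lattice ordered group with $C_\lambda^*(P)$ nuclear, and let $c:\cG\to G$ be unperforated. Assume that $\bX(\cG)$ is $\tilde\phi$-injective, and that $P$ is directed or all the left actions are injective. The following are equivalent:
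\begin{enumerate}[label=\upshape(\roman*)]
\item $\bX(\cG)$ is compactly aligned and its inclusion induces an isomorphism $\mathcal{NO}_{\bX(\cG)}\cong C_r^*(\cG)$;
\item $c^{-1}(P)$ generates $\cG$ and $U_p\cap U_q=U_{p\vee q}$ for all $p,q\in P$.
\end{enumerate}
\end{thm}
\begin{proof}
By \cite[Lemma~5.1]{CF}, the equalities in (ii) imply compact alignment, and they follow from compact alignment together with Nica covariance of the inclusion. When $\bX(\cG)$ is compactly aligned, our hypotheses and \cite[Proposition~4.6]{Se1} identify $\mathcal{NO}_{\bX(\cG)}$ with the covariance algebra. Since the equalities in (ii) imply \eqref{eq:R}, the result follows from Theorem~\ref{thm:main}.
\end{proof}

We return to general $P$. By Theorem~\ref{thm:reduced} and Proposition~\ref{prop:cocycle}, the isomorphism \eqref{eq:iso} holds for every admissible amenable cocycle. A theorem of Kranz gives a partial converse.

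\begin{prop}\label{prop:exact}
Suppose that $G$ is exact, $c:\cG\to G$ is unperforated, and $\cG_e$ is amenable. Then the inclusion induces the isomorphism \eqref{eq:iso} if and only if $c$ is admissible and amenable.
\end{prop}
\begin{proof}
Suppose that \eqref{eq:iso} holds. By Theorem~\ref{thm:reduced} and \eqref{eq:full}, $c$ is admissible and $C^*(\cG)=C_r^*(\cG)$. Being exact, $G$ acts amenably on a compact metrisable space $T$ \cite[Chapter~5]{BO}. Let $\cG$ act on $\cG^{(0)}\times T$ by $\gamma(s(\gamma),t):=(r(\gamma),c(\gamma)t)$. The cocycle induced by $c$ on the action groupoid is amenable, as we may pull back the maps $\xi_n$ from $T$. Its kernel $\cG_e\times T$ is amenable, so the action groupoid is amenable by Proposition~\ref{prop:cocycle}. The anchor map $\cG^{(0)}\times T\to\cG^{(0)}$ is proper and has a continuous section. By definition, $\cG$ is therefore strongly amenable at infinity. By \cite[Theorem~1.1]{Kr}, such a groupoid is amenable when its full and reduced $C^*$-algebras agree. Hence $c$ is amenable.
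\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Semigroup actions}

\begin{exam}
Let $\cG$ be the groupoid of a directed locally compact action of $P$ on a second-countable space, in the sense of Renault and Williams \cite{RW}. The calculations in \cite[Example~6.2]{CF} show that its cocycle is admissible. Hence $C_r^*(\cG)$ is always the reduced covariance algebra of $\bX(\cG)$. It is the full covariance algebra whenever $\cG$ or $\cU_P$ is amenable. In particular, this holds for all such actions of free monoids and of right-angled Artin monoids. Their semigroup $C^*$-algebras are nuclear \cite{Li}, although free groups and right-angled Artin groups are amenable only when they are abelian.
\end{exam}

\subsection{A non-amenable action with weak containment}

We now show that exactness cannot be dropped from Proposition~\ref{prop:exact}. Following Willett \cite{Wi}, we capture the full norm on a sequence of finite groupoids, using a theorem of Lubotzky and Shalom. To obtain a group action we combine this with Osajda's small cancellation labellings. The labelling creates limit points whose representations we cannot describe. We control them by a sum of squares argument, and only afterwards choose the finite groupoids and the group.

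Let $\FF$ be the free group on $a_1,a_2$, and write $u_w$ for the canonical unitaries in a full crossed product by $\FF$. The next lemma is a crossed product version of the noncommutative Fej\'er--Riesz theorem of McCullough \cite{McC}. The important point is that $E$ and the bound on $T$ do not depend on $A$.

\begin{lem}\label{lem:sos}
Let $\alpha$ be an action of $\FF$ on a unital $C^*$-algebra $A$, and let $E\subseteq\FF$ be a ball about the identity. Suppose that $f\in\sum_{w\in E}Au_w$ is positive and invertible in $A\rtimes\FF$. Then there is a positive matrix $T\in M_E(A)$ such that
\[
f=\sum_{v,w\in E}u_v^*T_{v,w}u_w\qquad\text{and}\qquad\|T_{v,w}\|\le\|f\|\quad\text{for all }v,w\in E.
\]
\end{lem}
\begin{proof}
Let $V:=\sum_{w\in E}Au_w$ and $W:=\sum_{w\in E^{-1}E}Au_w$. Let $\mathcal K\subseteq W$ be the cone of finite sums $\sum_ix_i^*x_i$ with $x_i\in V$. It suffices to show that $f\in\mathcal K$. Indeed, this gives a positive $T$ satisfying the first equation. Comparing coefficients at the identity then gives $\sum_v\alpha_v^{-1}(T_{v,v})\le\|f\|$, which implies the bound.

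If $x\in Au_v$ and $y\in Au_w$ with $v,w\in E$, then $x^*x$ and $y^*y$ lie in $A$, and so
\begin{multline*}
x^*y+y^*x+\|x\|^2+\|y\|^2\\
=(x+y)^*(x+y)+(\|x\|^2-x^*x)+(\|y\|^2-y^*y)\in\mathcal K.
\end{multline*}
Hence $1$ is an order unit for $\mathcal K$ in the self-adjoint part of $W$. Suppose that $f\notin\mathcal K$. By the Hahn--Banach theorem there is a self-adjoint linear functional $\varphi$ on $W$ with $\varphi(\mathcal K)\subseteq[0,\infty)$, $\varphi(1)=1$, and $\varphi(f)\le0$.

Let $H$ be the Hilbert space obtained from $V$ and the form $\varphi(x^*y)$, and write $[x]$ for the class of $x$. Left multiplication defines a representation $\pi$ of $A$ on $H$, because $x^*(\|b\|^2-b^*b)x\in\mathcal K$ for $b\in A$ and $x\in V$. For $i=1,2$, let $H_i^-$ and $H_i^+$ be the closed spans of the vectors $[bu_w]$ and $[bu_{a_iw}]$ respectively, where $b\in A$ and $w,a_iw\in E$. These subspaces reduce $\pi$. Left multiplication by $u_{a_i}$ gives a unitary $H_i^-\to H_i^+$ that intertwines $\pi$ and $\pi\circ\alpha_{a_i}$.

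Let $\sigma$ be a countably infinite multiple of $\bigoplus_{w\in\FF}\pi\circ\alpha_w$. Then $\sigma\circ\alpha_{a_i}\cong\sigma$, and $\sigma\oplus\rho\cong\sigma$ for every subrepresentation $\rho$ of $\pi$ or of $\pi\circ\alpha_{a_i}$. Let $\tilde\pi:=\pi\oplus\sigma$, acting on $\tilde H$. The restriction of $\tilde\pi$ to $\tilde H\ominus H_i^-$ and the restriction of $\tilde\pi\circ\alpha_{a_i}$ to $\tilde H\ominus H_i^+$ are both equivalent to $\sigma$. So the unitary $H_i^-\to H_i^+$ extends to a unitary on $\tilde H$ that intertwines $\tilde\pi$ and $\tilde\pi\circ\alpha_{a_i}$.

Since $\FF$ is free, these two unitaries and $\tilde\pi$ define a representation $\Pi$ of $A\rtimes\FF$. Induction on word length gives $\Pi(u_w)[1]=[u_w]$ for $w\in E$. Hence the vector state of $[1]$ takes the value $\varphi(f)\le0$ at $f$. This is impossible, because $f$ is positive and invertible.
\end{proof}

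For trivial actions, the analogue of the next lemma is due to Pisier \cite[Lemma~5.1]{Pi}.

\begin{lem}\label{lem:product}
Let $X=\bigsqcup_{n\ge1}X_n$ be a disjoint union of finite $\FF$-sets. Every countable subset of $\ell^\infty(X)$ lies in a separable unital $\FF$-invariant $C^*$-subalgebra $D\supseteq c_0(X)$ such that
\begin{equation}\label{eq:sup}
\|f\|=\sup_n\|f_n\|\qquad\text{for all }f\in D\rtimes\FF,
\end{equation}
where $f_n$ is the image of $f$ in the full crossed product $C(X_n)\rtimes\FF$.
\end{lem}
\begin{proof}
Let $f$ be a finite sum $\sum_wb_wu_w$ with $b_w\in\ell^\infty(X)$, and let $t>\sup_n\|f_n\|$. Choose a ball $E$ that supports $f^*f$, and apply Lemma~\ref{lem:sos} to each $t^2-f_n^*f_n$. The resulting matrices are uniformly bounded, so they assemble into a positive matrix $T(f,t)\in M_E(\ell^\infty(X))$ with
\[
t^2-f^*f=\sum_{v,w\in E}u_v^*T(f,t)_{v,w}u_w.
\]
If an invariant unital $C^*$-subalgebra $D$ contains the coefficients of $f$ and the entries of $T(f,t)$, then this identity shows that $\|f\|\le t$ in $D\rtimes\FF$.

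Let $D_0$ be a countable invariant unital $*$-algebra over $\mathbb Q+i\mathbb Q$ that contains the given set and the point masses. Given $D_k$, let $D_{k+1}$ be another such algebra that contains $D_k$ and the entries of $T(f,t)$, for all $f$ with coefficients in $D_k$ and all rational $t>\sup_n\|f_n\|$. Let $D$ be the closure of $\bigcup_kD_k$. Then \eqref{eq:sup} holds on a dense subset of $D\rtimes\FF$, and hence everywhere.
\end{proof}

We need three results from group theory. A labelling of a graph by a set $\Lambda$ assigns an orientation and a letter of $\Lambda$ to each edge, so that every path reads a word in $\Lambda^{\pm1}$. It is \emph{reduced} if non-backtracking paths read reduced words.

\begin{enumerate}[label=\upshape(G\arabic*)]
\item (Osajda \cite[Theorem~2.7]{Os}.) Let $(\Theta_n)$ be finite connected graphs of uniformly bounded degree, with girth tending to infinity and with bounded ratio of diameter to girth. After passing to a subsequence, $\bigsqcup_n\Theta_n$ has a reduced labelling by a finite set with the following property. The word read on a non-backtracking path in $\Theta_n$ of length at least $\girth(\Theta_n)/6$ is read on no other path in $\bigsqcup_m\Theta_m$.
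\item (Gromov, Ollivier, Gruber; see \cite[Lemma~2.15]{GS}.) Let $\Gamma$ have a reduced labelling by $\Lambda$ that satisfies the $Gr'(1/6)$ condition. This means that if $\beta$ is a subpath of a simple closed path $\gamma$ and $|\beta|\ge|\gamma|/6$, then every path reading the same word as $\beta$ is the image of $\beta$ under a label-preserving automorphism of $\Gamma$. Let $G$ be the group generated by $\Lambda$ whose relators are the words read on closed paths in $\Gamma$. Then every label-preserving map from a component of $\Gamma$ to the Cayley graph of $G$ is isometric.
\item (Lubotzky and Shalom \cite[Theorem~2.2]{LS}.) If $N$ is a finitely generated free group, then the direct sum of the regular representations of the finite quotients of $N$ is faithful on $C^*(N)$.
\end{enumerate}

\begin{thm}\label{thm:counter}
There is a non-amenable action of a finitely generated group $G$ on a second-countable locally compact Hausdorff space $\widetilde Z$ such that
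\[
C_0(\widetilde Z)\rtimes G=C_0(\widetilde Z)\rtimes_rG.
\]
For $\cG=\widetilde Z\rtimes G$ and $P=G$, the inclusion of $\bX(\cG)$ induces the isomorphism \eqref{eq:iso}, although the canonical cocycle is not amenable.
\end{thm}
\begin{proof}
\emph{Step 1: the compact space.} Choose finite-index normal subgroups $N_n$ of $\FF$ such that the Cayley graphs $\Theta_n$ of $X_n:=\FF/N_n$ satisfy the hypotheses of (G1). Here the edges join $x$ to $a_1x$ and $a_2x$. For example, send $a_1$ and $a_2$ to
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$
in $\mathrm{SL}_2(\ZZ/p\ZZ)$ for odd primes $p$. The girth is at least a constant multiple of $\log p$ \cite{Mar}, and the diameter is $O(\log p)$ because these graphs are expanders \cite[Chapter~4]{Lu}. Pass to a subsequence and fix a labelling by a finite set $\Lambda$ as in (G1).

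Let $\FF$ act on $X:=\bigsqcup_nX_n$ by left multiplication. For $a\in\{a_1^{\pm1},a_2^{\pm1}\}$ and $l\in\Lambda^{\pm1}$, consider the set of $x\in X$ for which the edge from $x$ to $a^{-1}x$ reads $l$. Apply Lemma~\ref{lem:product} to the indicator functions of these sets, and write the resulting algebra as $D=C(Z)$. Then $Z$ is a compact metrisable $\FF$-space, and $X$ is a dense open discrete subset of $Z$. Put $Y:=Z\setminus X$.

\emph{Step 2: the finite covers.} We have $C(X_n)\rtimes\FF\cong M_{|X_n|}(C^*(N_n))$. Let $N'\subseteq N_n$ be a finite-index normal subgroup of $\FF$. Under this isomorphism, the natural representation on $\ell^2(\FF/N')$ is the matrix amplification of the regular representation of $N_n/N'$. Any finite collection of finite-index subgroups of $N_n$ has such an $N'$ in its intersection. By (G3), we can therefore choose $N'$ so that this representation approximates the norms of finitely many given elements as closely as we like.

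Fix a dense sequence $(f^{(j)})$ in $D\rtimes\FF$. For each $n$, choose such a subgroup $N_n'$ for which the representation $\pi_n$ of $D\rtimes\FF$ on $\ell^2(\FF/N_n')$ satisfies $\|\pi_n(f^{(j)})\|\ge\|f^{(j)}_n\|-1/n$ for all $j\le n$. By density,
\begin{equation}\label{eq:limsup}
\limsup_n\|f_n\|=\limsup_n\|\pi_n(f)\|\qquad\text{for all }f\in D\rtimes\FF.
\end{equation}

\emph{Step 3: the group.} The Cayley graph $\Theta_n'$ of $\FF/N_n'$ is a normal cover of $\Theta_n$. Give $\Gamma:=\bigsqcup_n\Theta_n'$ the pulled-back labelling, which is reduced. Let $\beta$ be a subpath of a simple closed path $\gamma$ in $\Theta_n'$, with $|\beta|\ge|\gamma|/6$. Then $|\beta|\ge\girth(\Theta_n)/6$. By (G1), any path in $\Gamma$ that reads the same word as $\beta$ has the same projection to $\bigsqcup_m\Theta_m$, and so is the image of $\beta$ under a deck transformation. Thus $\Gamma$ satisfies $Gr'(1/6)$. Let $G$ be the group associated to $\Gamma$ in (G2), with the word length $|\cdot|$ given by $\Lambda$.

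\emph{Step 4: the partial action.} Let $x\in X$, and let $w=b_1\cdots b_k$ with each $b_i\in\{a_1^{\pm1},a_2^{\pm1}\}$. Define $\ell(x,w)\in G$ to be the word read along the path $x,\ b_1^{-1}x,\ b_2^{-1}b_1^{-1}x,\ \ldots,\ w^{-1}x$. By the choice of $D$, each $\ell(\cdot,w)$ extends to a locally constant function on $Z$. By continuity,
\[
\ell(z,vw)=\ell(z,v)\,\ell(v^{-1}z,w)\qquad\text{for }z\in Z\text{ and }v,w\in\FF.
\]
Moreover,
\begin{equation}\label{eq:length}
|\ell(z,w)|=
\begin{cases}
\min\{|v|:v\in wN_n'\}&\text{if }z\in X_n,\\
|w|&\text{if }z\in Y.
\end{cases}
\end{equation}
The first case follows by lifting the path to $\Theta_n'$ and applying (G2). The second follows from the first by continuity, because the girths tend to infinity.

Consequently, for $z\in X_n$ we have $\ell(z,v)=\ell(z,w)$ if and only if $vN_n'=wN_n'$. For $z\in Y$ this equality holds if and only if $v=w$. In both cases it implies that $v^{-1}z=w^{-1}z$. We can therefore define a partial action of $G$ on $Z$ by
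\[
U_g:=\{z:\ell(z,w)=g\text{ for some }w\in\FF\},\qquad \ell(z,w)^{-1}z:=w^{-1}z.
\]
By \eqref{eq:length}, only words $w$ with $|w|=|g|$ are needed in the definition of $U_g$. Hence every $U_g$ is clopen.

Let $\cH$ be the transformation groupoid of this partial action. The map $(z,w)\mapsto(z,\ell(z,w))$ is a surjective homomorphism $Z\rtimes\FF\to\cH$. It is a local homeomorphism and fixes the units, so summing over its fibres gives a surjective $*$-homomorphism
\[
\kappa:C_c(Z\rtimes\FF)\to C_c(\cH).
\]
The same map identifies $Y\rtimes\FF$ with $\cH|_Y$. Each $\cH|_{X_n}$ is finite, and its source fibre at the identity coset is $\FF/N_n'$. The regular representation at this unit sends $\kappa(f)$ to $\pi_n(f)$, and so
\begin{equation}\label{eq:reg}
\|\pi_n(f)\|\le\|\kappa(f)\|_r\qquad\text{for all }f\in C_c(Z\rtimes\FF).
\end{equation}

\emph{Step 5: $\cH$ is not amenable, but $C^*(\cH)=C_r^*(\cH)$.} A weak$^*$ cluster point of the uniform probability measures on the sets $X_n$ is an $\FF$-invariant probability measure on $Y$. Since $\FF$ is not amenable, it follows that $Y\rtimes\FF$ is not amenable. This is a closed subgroupoid of $\cH$, so $\cH$ is not amenable.

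Let $\pi$ be an irreducible representation of $C^*(\cH)$. The projections $1_{X_n}$ are central. If $\pi(1_{X_n})\ne0$ for some $n$, then $\pi$ factors through the algebra of the finite groupoid $\cH|_{X_n}$, and so is contractive for the reduced norm. Otherwise, $\pi\circ\kappa$ extends to a representation of $D\rtimes\FF$ that kills every $1_{X_n}$. For $f\in C_c(Z\rtimes\FF)$, equations \eqref{eq:sup}, \eqref{eq:limsup}, and \eqref{eq:reg} then give
\[
\|\pi(\kappa(f))\|\le\inf_k\big\|f\,(1-1_{X_1\cup\cdots\cup X_k})\big\|=\limsup_n\|f_n\|\le\|\kappa(f)\|_r.
\]
Since $\kappa$ is surjective, we conclude that $C^*(\cH)=C_r^*(\cH)$.

\emph{Step 6: the global action.} We pass to the enveloping action of Abadie \cite{Ab}. Let $\widetilde Z$ be the quotient of $G\times Z$ by the relation $(h,z)\sim(hg,g^{-1}z)$ for $z\in U_g$, with $G$ acting by left multiplication in the first coordinate. The quotient map is open, and the relation is closed because each $U_g$ is clopen. So $\widetilde Z$ is second-countable, locally compact, and Hausdorff. It contains $Z$ as a compact open set that meets every orbit, and the reduction of $\cG:=\widetilde Z\rtimes G$ to $Z$ is $\cH$. In particular, $\cG$ is not amenable.

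The projection $1_Z$ is full in $C^*(\cG)$. The corner $1_ZC^*(\cG)1_Z$ is a completion of $C_c(\cH)$ in a $C^*$-norm between the reduced and full norms, and these agree by Step~5. Hence the kernel of $C^*(\cG)\to C_r^*(\cG)$ meets this corner trivially, and so is zero. This proves the first assertion.

When $P=G$, the canonical cocycle on $\cG$ is admissible, since $r(\cG_g)=\widetilde Z$ for every $g$. Theorem~\ref{thm:reduced} and \eqref{eq:full} give the isomorphism \eqref{eq:iso}. As $\cG_e=\widetilde Z$ is amenable and $\cG$ is not, Proposition~\ref{prop:cocycle} shows that the cocycle is not amenable.
\end{proof}

\end{document}
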